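\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\it Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\title{\Large\bf Positive scalar curvature and the Dolbeault operator\\
on uniruled K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a compact K\"ahler manifold of any dimension carries a Hermitian
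metric of positive Riemannian scalar curvature if and only if it is uniruled.
If such a manifold is spin, then its Dolbeault operator on $K^{\frac12}$ is
invertible, so that $H^q(M,{\mathcal O}(K^{\frac12}))=0$ for every $q$. The
metrics come from a non-K\"ahler perturbation of the K\"ahler--Ricci flow which
has no finite time singularities. Examples show that in the existence theorem
the manifold has to be assumed K\"ahler, while the metric cannot be required to
be K\"ahler.
\\[4mm]
{\bf Running title:} Positive scalar curvature on uniruled manifolds
\\[2mm]
{\bf MS classification:} 53C55; 53C21; 53C27; 53E30; 32J27
\end{abstract}

\section{Introduction}

On a compact spin manifold positive scalar curvature excludes harmonic spinors,
by the theorem of Lichnerowicz. For a K\"ahler metric Hitchin \cite{H}
identified these spinors with the cohomology of $K^{\frac12}$, the square root of
the canonical bundle defined by the spin structure. For a Hermitian metric this
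cohomology is instead the kernel of the Dolbeault operator
$\Box=\sqrt2(\bp+\bp^*)$, which differs from the Dirac operator by a torsion term.
Nevertheless, Alexandrov, Grantcharov and Ivanov \cite{AGI} showed that it
vanishes on any Hermitian spin surface whose scalar curvature is non-negative and
somewhere positive. They also estimated the first eigenvalue of $\Box$ when the
conformal scalar curvature is non-negative. Their vanishing argument uses that
on a surface $H^0$, Serre duality and the index determine all the cohomology.

Two questions arise in higher dimension. Which complex manifolds carry a
Hermitian metric of positive scalar curvature? Does the cohomology of
$K^{\frac12}$ vanish on them? Here and below, scalar curvature without further
qualification means that of the Levi-Civita connection.

A necessary condition is known. Yang \cite{Y2} proved that if the scalar
curvature of a compact Hermitian manifold is non-negative and somewhere
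positive, then $K$ is not pseudo-effective. A compact K\"ahler manifold whose
canonical bundle is not pseudo-effective is {\it uniruled}, i.e.\ covered by
rational curves. This is due to Boucksom, Demailly, P\u aun and Peternell
\cite{BDPP} in the projective case and to Ou \cite{O} in general.

The converse has been sought among K\"ahler metrics. For surfaces it holds, by
work of Yau \cite{Yau1} completed by Brown \cite{Br}; see also LeBrun \cite{L}.
In every dimension $n\ge3$, however, Sha and Wang \cite{SW} recently found
uniruled projective manifolds on which all K\"ahler metrics have negative total
scalar curvature. Converses among Hermitian metrics are available for the scalar
curvature of the Chern connection \cite{CRS,Y1}. They give no control of the
torsion, whose square enters the Riemannian scalar curvature with a negative
sign.

In this paper we answer both questions for all compact K\"ahler manifolds.

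\begin{thm}\label{th1}
For a compact connected K\"ahler manifold $M$ of dimension $n\ge1$ the following
are equivalent:

(i) $M$ is uniruled.

(ii) $M$ admits a Hermitian metric of positive scalar curvature.

(iii) $M$ admits a Hermitian metric whose scalar curvature is non-negative and
somewhere positive.
\end{thm}

\begin{thm}\label{th2}
Let $M$ be a compact K\"ahler manifold satisfying these conditions, and suppose
that $M$ is spin. Then for every square root $K^{\frac12}$ of the canonical
bundle
$$H^q(M,{\mathcal O}(K^{\frac12}))=0,\qquad q=0,1,\dots,n.$$
\end{thm}

The new implication in Theorem~\ref{th1} is (i)$\Rightarrow$(ii). Since
uniruledness is a bimeromorphic property, we obtain at once

\begin{cor}\label{cor}
The existence of a Hermitian metric of positive scalar curvature is a
bimeromorphic invariant of compact K\"ahler manifolds. A uniruled compact
K\"ahler spin manifold has zero $\widehat A$-genus and zero $\alpha$-invariant.
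\end{cor}

Yang \cite{Y2} conjectured that $\widehat A=0$ for compact K\"ahler spin
manifolds of Kodaira dimension $-\infty$. Corollary~\ref{cor} proves this for
all those that are uniruled.

The proof does not use the minimal model program. Over a K\"ahler manifold
$(M,\Omega)$ we consider the Vaisman metric, in one more complex dimension, with
fibres of size $\e$. Its fundamental form satisfies
$i\p\bp\hat g=-\e\Omega^2\le0$. We let it evolve by the Ricci form of the Bismut
connection. For $\e=0$ the induced flow on $M$ would be the K\"ahler--Ricci flow.
For $\e>0$ the torsion keeps rational curves from shrinking to points, as in the
five-brane throat of \cite{CHS}, and we show in Section~3 that the solution
exists for all time. If $M$ is uniruled, this forces the function $u$ which
describes the connection to reach the size $1/\e$ at a fixed time. In Section~4
we show by a monotonicity formula that this is possible only if the metric on
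$M$ has become conformal to one of positive scalar curvature. Section~5 contains
the examples.

Several of our tools are adapted from earlier work. The evolution equation is
that of the pluriclosed flow of Streets and Tian \cite{ST}, although our metrics
are not pluriclosed; for a related system see \cite{GGS}. The use of
$T^*\oplus T$ in Lemma~\ref{ext} follows Jordan and Streets \cite{JS} and
Garcia-Fernandez, Jordan and Streets \cite{GJS}. Lemma~\ref{mono} extends to our
metrics the formulas of Perelman \cite{P} and Streets \cite{S}. Maximizing over
holomorphic discs, and varying them along frames which are unitary on the
boundary, is the method introduced in \cite{OAI} for Kobayashi's ampleness
conjecture; see also \cite{I,QT}. We use a parabolic form of it.

\section{Preliminaries}

Let $g_{i\bar j}$ be a Hermitian metric, which we identify with the form
$ig_{i\bar j}dz^i\wedge d\bar z^j$. Let $\nabla$ be its Chern connection and
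$\Delta=g^{i\bar j}\p_i\p_{\bar j}$. Repeated lower indices are summed in a
unitary frame. Put
\begin{gather*}
T_{ij\bar l}=\p_ig_{j\bar l}-\p_jg_{i\bar l},\qquad \tau_i=T_{ij\bar j},\qquad
Q_{i\bar j}=T_{ik\bar l}\overline{T_{jk\bar l}},\qquad |T|^2=\tr Q,\\
\Psi_{i\bar jk\bar l}=\p_{\bar j}T_{ik\bar l}-\p_{\bar l}T_{ik\bar j},\qquad
E_{i\bar j}=-\Psi_{i\bar jk\bar k},\qquad \beta_{ij}=\p_i\tau_j-\p_j\tau_i,\\
S_{i\bar j}=-g^{k\bar l}\p_k\p_{\bar l}g_{i\bar j}
+g^{k\bar l}g^{p\bar q}\p_kg_{i\bar q}\,\p_{\bar l}g_{p\bar j},\qquad
s_C=\tr S=-\Delta\log\det g .
\end{gather*}
Thus $\Psi$ is the form $i\p\bp g$, and $s_C$ is the Chern scalar curvature. The
$(1,1)$-part of the Ricci form of the Bismut connection is
$$b_{i\bar j}=-\p_i\p_{\bar j}\log\det g+\p_{\bar j}\tau_i+\p_i\bar\tau_j .$$
Expand this at a point where $g_{i\bar j}=\delta_{ij}$. The second order terms
are $\Psi_{i\bar jk\bar k}-\p_k\p_{\bar k}g_{i\bar j}$ and the remaining terms
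are $\p_kg_{i\bar l}\,\overline{\p_kg_{j\bar l}}-Q_{i\bar j}$. Hence
\begin{equation}\label{b}
b=S-Q-E.
\end{equation}
Let $h=-g^{i\bar j}\p_{\bar j}\tau_i$. From
$\p_i(g^{i\bar j}\det g)=g^{i\bar j}\tau_i\det g$ we get the first of the
formulas
\begin{equation}\label{h}
|\tau|^2-h=(\det g)^{-1}\p_i\p_{\bar j}(g^{i\bar j}\det g),\qquad
2h=|T|^2+\tr E .
\end{equation}
It shows that $h$ is real, and then the second formula is the trace of
(\ref{b}). The Riemannian scalar curvature is (\cite{G}; see also the Appendix
of \cite{Y2})
\begin{equation}\label{s}
s=2s_C+2h-2|\tau|^2-\tfrac12|T|^2 .
\end{equation}
Finally, $\p^2=0$ says that the cyclic sum over $i,j,k$ of
$\nabla_kT_{ij\bar l}+T_{ki\bar p}T_{pj\bar l}$ vanishes. Contracting $k$ with
$\bar l$ gives
\begin{equation}\label{div}
\nabla_kT_{ij\bar k}=-\beta_{ij}.
\end{equation}

From here on $(M,\Omega)$ is a compact connected K\"ahler manifold of dimension
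$n$, with $\int_M\Omega^n=1$ and Ricci form $\Ric$. We put $N=n+1$. On an open
set $U$ where $\Omega=i\p\bp\kappa$, consider $U\times\C$ with the fibre
coordinate $z^0=w$ and the function
$$r=w+\bar w+\kappa .$$
Two such charts are locally related by a holomorphic change $w\mapsto w+a(z)$
preserving $r$, where $a$ is unique up to an imaginary constant. Therefore
tensors whose coefficients do not depend on $w$ have a global meaning: they are
sections of vector bundles over $M$. We call them {\it invariant tensors on}
$P$. (If $\Omega$ is the curvature of a line bundle, one may think of $P$ as the
associated $\C^*$-bundle. We never need $P$ to exist as a manifold.) Invariant
functions are functions on $M$, and the Laplacian of an invariant metric acts on
them as an elliptic operator on $M$. Forms pulled back from $M$ are called {\it
basic}. The Chern curvature of an invariant metric is a basic $2$-form with
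values in the endomorphisms.

For $0<\e\le1$ we study the flow of invariant metrics
\begin{equation}\label{flow}
\dot g=-b,\qquad g_{i\bar j}(0)=\hat g_{i\bar j}=r_{i\bar j}+\e\,r_ir_{\bar j}.
\end{equation}
We write $\HH=\p_t-\Delta$ and $\sigma=\Delta r=\tr_g\Omega>0$.

\begin{lem}\label{str}
The problem (\ref{flow}) has a smooth solution on a maximal interval $[0,t_*)$.
It satisfies $\Psi(v,\bar v,v',\bar v')\le0$ for all $(1,0)$-vectors $v,v'$, and
$0\le E\le2\e\sigma\Omega$. Moreover
$$g=\omega+\e\,i\p\rho\wedge\bp\rho,\qquad \rho=r+u,$$
where $\omega=\omega(t)$ is a Hermitian metric on $M$ and $u$ is a real function
with
\begin{equation}\label{u}
\HH u=\sigma,\qquad u(0)=0,\qquad u\ge0,\qquad \e\dot u^2\le|\tau|^2 .
\end{equation}
For every closed real $(n-1,n-1)$-form $\eta$ on $M$,
\begin{equation}\label{class}
\int_M(\omega+\e\,i\p u\wedge\bp u)\wedge\eta
=\int_M\bigl((1+2\e u)\Omega-t\Ric\bigr)\wedge\eta .
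\end{equation}
\end{lem}

\pf The initial value of $\Psi$ is
$\hat\Psi_{i\bar jk\bar l}=-2\e(r_{i\bar j}r_{k\bar l}-r_{i\bar l}r_{k\bar j})$.
Since $\p\bp b=0$, any solution has $\Psi=\hat\Psi$. This gives the inequalities
for $\Psi$ and $E$, and by (\ref{b}) it gives
\begin{equation}\label{par}
\dot g_{i\bar j}=-S_{i\bar j}+Q_{i\bar j}-g^{k\bar l}\hat\Psi_{i\bar jk\bar l}.
\end{equation}
This is a strictly parabolic system on $M$, so it has a unique maximal solution.
For that solution let $\Xi=\Psi-\hat\Psi$. Then
$\dot g_{i\bar j}=-b_{i\bar j}+g^{k\bar l}\Xi_{i\bar jk\bar l}$. Apply $\p\bp$
and use $\p\Xi=\bp\Xi=0$. We find that
$\dot\Xi-g^{k\bar l}\p_k\p_{\bar l}\Xi$ is linear in $\Xi$ and its first
derivatives. Hence $\Xi=0$, and (\ref{flow}) holds.

Define $u=-\e^{-1}\int_0^t\bar\tau_0\,dt$. By invariance
$\dot g_{i\bar0}=-\p_i\bar\tau_0$, so $g_{i\bar0}=\e\p_i(r+u)$. Then
$$\e\dot u=-\bar\tau_0=g^{i\bar j}\p_{\bar j}g_{i\bar0}=\e(\sigma+\Delta u).$$
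By the maximum principle $u$ is real and non-negative. It follows that
$\omega=g-\e i\p\rho\wedge\bp\rho$ is basic and positive on $M$. Also
$|\tau|^2\ge|\tau_0|^2/g_{0\bar0}=\e\dot u^2$.

Since $\det g=\e\det\omega$, integration of (\ref{flow}) gives
$$g_{i\bar j}=\hat g_{i\bar j}-t\Ric_{i\bar j}+\p_{\bar j}a_i+\p_i\bar a_j,
\qquad a=\int_0^t\Bigl(\tfrac12\p\log\frac{\omega^n}{\Omega^n}-\tau\Bigr)dt .$$
As $a_0=\e u$, the form $a'=a-\e u\,\p r$ is basic. Substituting it, we obtain
$$\omega_{i\bar j}+\e u_iu_{\bar j}=(1+2\e u)r_{i\bar j}-t\Ric_{i\bar j}
+\p_{\bar j}a'_i+\p_i\bar a'_j ,$$
and (\ref{class}) follows by Stokes' theorem. \qed

The function which we shall control is
$$R=s_C-|\tau|^2 .$$
Let $F=\Omega+i\p\bp u$, and denote by $T^M$ and $s^M$ the torsion and the
Riemannian scalar curvature of $\omega$. We have
$T_{ij\bar l}=T^M_{ij\bar l}+\e(\rho_j\rho_{i\bar l}-\rho_i\rho_{j\bar l})$, and
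$\sqrt\e\,\p\rho$ is a unit form orthogonal to the basic ones. Together with
$\Psi=\hat\Psi$ and (\ref{h}) this gives
\begin{equation}\label{anom}
i\p\bp\omega=\e(F^2-\Omega^2),\qquad
h=\tfrac12|T^M|^2+\e\bigl(|F|^2+\sigma^2-|\Omega|^2\bigr).
\end{equation}
Here $|F|^2$ and $|\Omega|^2\le\sigma^2$ are the sums of the squares of the
eigenvalues with respect to $\omega$. The function $s_C$ and the first expression
in (\ref{h}) are the same for $g$ and for $\omega$. So (\ref{s}), applied to
$\omega$, yields
\begin{equation}\label{sM}
s^M=2R+2h-\tfrac12|T^M|^2\ge2R .
\end{equation}

We also need a Bochner formula. Let $V$ be a bundle of invariant tensors with
Hermitian metrics $G(t)$ and a time independent $(0,1)$-connection $D''$, which
need not be integrable. Let $D$ be the unitary connection extending $D''$, let
$\RR$ be its curvature, and put $\mathcal K=\RR_{k\bar k}$. Define the {\it
defect} $Z$ by
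$$\dot G(x,x)=\langle(Z-\mathcal K)x,x\rangle .$$
Defects pass to duals and tensor products in the same way as curvatures. By
(\ref{b}) the holomorphic tangent bundle $TP$ has defect $Q+E$, and $T^*P$ has
defect $-(Q+E)\le0$.

\begin{lem}\label{boch}
(i) Let $\hat G=G(0)$, and let $\hat{\mathcal K}$ be the $g(t)$-trace of its
curvature. Then
$\HH\log\tr_{\hat G}G\le\lambda_{\max}(Z)+|\hat{\mathcal K}|_{\hat G}$.

(ii) For a $V$-valued $(1,0)$-form $\xi$ put $p_{i\bar j}=D_{\bar j}\xi_i$ and
$\Theta_{j\bar k}=\overline{T_{ki\bar j}}\,\xi_i$. If
$\dot\xi_i=D_kp_{i\bar k}+T_{ik\bar j}c_{j\bar k}+e_i$ for some tensors $c,e$,
then
$$\HH|\xi|^2\le-|p|^2-|\Theta|^2-2\re\langle c,\Theta\rangle+2|e||\xi|
+\langle Z\xi,\xi\rangle .$$
\end{lem}

\pf For any section $x$, commuting derivatives in $\Delta|x|^2$ gives
$$\HH|x|^2=2\re\langle\dot x-D_kD_{\bar k}x,x\rangle-|Dx|^2+\langle Zx,x\rangle .$$
For (i) take the identity section of $(V,\hat G)^*\otimes(V,G)$. It satisfies
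$D''x=0$, and hence $\bigl|\p|x|^2\bigr|\le|x||Dx|$. For (ii) take $x=\xi$ in
$T^*P\otimes V$, and use $Q(\xi,\xi)=|\Theta|^2$ and
$\langle T_{ik\bar j}c_{j\bar k},\xi_i\rangle=-\langle c,\Theta\rangle$. \qed

\section{Existence of the flow for all time}

The aim of this section is the following.

\begin{prop}\label{exist}
For every $0<\e\le1$ we have $t_*=\infty$ and
$$0\le\e u\le C(1+t),$$
where $C$ depends only on $(M,\Omega)$.
\end{prop}

We first reduce the existence to the bound for $u$.

\begin{lem}\label{ext}
If $t_*<\infty$, then $u$ is unbounded on $M\times[0,t_*)$.
\end{lem}

\pf Suppose that $u$ is bounded. Constants in this proof may depend on $\e$,
$t_*$ and $\sup u$. The curvature of $\hat g$ is basic, so
Lemma~\ref{boch}(i) for $T^*P$ gives $\HH\log\tr_g\hat g\le C\sigma=C\HH u$.
Hence $g\ge C^{-1}\hat g$, and $0\le E\le Cg$.

On $V=T^*P\oplus TP$ consider the metric $g^{-1}\oplus g$ and the
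$(0,1)$-connection $\nabla_{\bar l}+a_{\bar l}$, where
$a_{\bar l}(\alpha,v)=(T_{ij\bar l}v^idz^j,0)$. The $(1,0)$-part of its unitary
extension is $\nabla_k-a_{\bar k}^*$, so
$$\mathcal K=[\nabla_k,\nabla_{\bar k}]+\nabla_ka_{\bar k}+(\nabla_ka_{\bar k})^*
-a_{\bar k}^*a_{\bar k}+a_{\bar k}a_{\bar k}^* .$$
Write $\beta(v)_j=\beta_{ij}v^i$. By (\ref{div}), for $x=(\alpha,v)$,
$$\langle\mathcal Kx,x\rangle=(S-Q)(v,v)-(S-Q)(\alpha,\alpha)
-2\re\langle\beta(v),\alpha\rangle .$$
From (\ref{flow}) we have
\begin{equation}\label{Tdot}
\dot T_{ij\bar l}=-\p_{\bar l}\beta_{ij}.
\end{equation}
Therefore the automorphism
$I_t(\alpha,v)=(\alpha+\int_0^t\beta(v)\,dt,\,v)$ carries the
$(0,1)$-connection at time $0$ to the one at time $t$. We fix the former and put
$G=I_t^*(g^{-1}\oplus g)$. If $I_tx=(\alpha,v)$, then
$$\dot G(x,x)=-b(v,v)+b(\alpha,\alpha)+2\re\langle\beta(v),\alpha\rangle .$$
By (\ref{b}) the defect of $G$ is
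$\langle Zx,x\rangle=E(v,v)-E(\alpha,\alpha)$, which is bounded.
Lemma~\ref{boch}(i) now gives $G\le C\hat G$. Since $\det G=\det\hat G$, the
metrics $G$ and $\hat G$ are uniformly equivalent. Restricting to $T^*P$, we see
that so are $g$ and $\hat g$.

Let $\Upsilon=D(t)-D(0)$, a $(1,0)$-form with values in
$\operatorname{End}V$, and $p_{i\bar j}=D_{\bar j}\Upsilon_i$. The form
$\Upsilon$ controls the first space derivatives of $G$, and hence those of $g$
and $I_t$. Denote by $O$ any term bounded by $C(1+|\Upsilon|)$. Then $T=O$. Since
$\Psi$ is fixed, $Z$ is a smooth function of the point, $g$ and $I_t$, so $DZ=O$.
The part $\RR^{0,2}$ is fixed and $\RR^{2,0}$ is minus its adjoint, so
$D\RR^{2,0}=O$. We have $\dot\Upsilon_i=D_i(Z-\mathcal K)$ and
$\RR_{i\bar j}=\RR_{i\bar j}(0)-p_{i\bar j}$. The Bianchi identity
$$D_i\RR_{k\bar l}-D_k\RR_{i\bar l}+T_{ik\bar j}\RR_{j\bar l}+D_{\bar l}\RR_{ik}=0$$
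therefore gives
$$\dot\Upsilon_i=D_kp_{i\bar k}-T_{ik\bar j}p_{j\bar k}+O .$$
By Lemma~\ref{boch}(ii) with $c=-p$,
$$\HH|\Upsilon|^2\le-|p-\Theta|^2+C(1+|\Upsilon|^2).$$
So $\Upsilon$ is bounded, and $g$ is bounded in $C^1(M)$. By (\ref{par}), $\HH$
applied to each local coefficient of $g$ is now bounded. The Krylov--Safonov,
$L^p$ and Schauder estimates successively bound all derivatives of $g$ up to
$t_*$. Thus the solution extends past $t_*$, a contradiction. \qed

To bound $u$ we use holomorphic discs. Let $\D$ be the unit disc with coordinate
$\zeta$. In this section $\int_\D$ is taken with respect to Lebesgue measure
divided by $\pi$, and $\oint$ is the mean value over the unit circle. Thus
$\int_\D\p_{\bar\zeta}a=\oint\zeta a$.

\begin{lem}\label{area}
There is $C_0=C_0(M,\Omega)$ with the following property. Let $f:\D\to M$ be
holomorphic, and let $\ell\in C(\overline\D)$ be a real function with
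$\ell_{\zeta\bar\zeta}=|f'|_\Omega^2$. Then for every bounded smooth real
function $v$ on $\D$
$$\oint\ell-\ell(0)\le
C_0\Bigl(1+\sup|v|+\int_\D|\p_\zeta(\ell+v)|^2\Bigr).$$
\end{lem}

\pf Let $\lambda(y)$ and $\tilde\lambda(y)$ be the means of $\ell$ and $\ell+v$
over $|\zeta|=e^y$. Then $\lambda'(y)=2\int_{|\zeta|<e^y}|f'|^2_\Omega$ is
non-decreasing. By the mean value inequality for holomorphic curves of small
area (\cite{MS}, Lemma~4.3.1) there are $a,C>0$, depending only on $(M,\Omega)$,
such that $\lambda'(y)\le a$ implies $|f'|^2_\Omega\le Ce^{-2y}$ on
$|\zeta|\le e^y/2$. Let $y_0=\sup\{y<0:\lambda'(y)\le a\}$. It follows that
$\lambda(y_0)-\ell(0)\le C$.

Put $J=\lambda(0)-\lambda(y_0)$. Then $a|y_0|\le J$, and
$$J-2\sup|v|\le\int_{y_0}^0|\tilde\lambda'|\,dy
\le\frac{a|y_0|}2+\frac1{2a}\int_{y_0}^0|\tilde\lambda'|^2dy
\le\frac J2+\frac1a\int_\D|\p_\zeta(\ell+v)|^2 .$$
This bounds $J$ as required. \qed

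By a {\it disc} we mean a pair $\gamma=(f,\ell)$ as in Lemma~\ref{area} such
that $f$ is continuous on $\overline\D$, $\ell(0)=0$, and the means of
$|f'|_\Omega^2+|\ell_\zeta|^2$ over the circles $|\zeta|=\mathrm{const}<1$ are
bounded. Locally $\gamma$ is a holomorphic lift of $f$ to $P$ with
$r\circ\gamma=\ell$, unique up to an imaginary translation of $w$. So invariant
tensors can be evaluated along $\gamma$.

Discs have convenient charts. By a theorem of Forstneri\v c (\cite{F},
Theorem~1.2), the graph of a map $\overline\D\to M$ which is continuous, and
holomorphic in $\D$, has a neighbourhood in $\C\times M$ that is fibrewise
biholomorphic to an open set in a holomorphic vector bundle over a neighbourhood
of $\overline\D$. Trivialize the bundle and take a thin tube around a polynomial
approximation of the graph. The neighbourhood then has the form
$\D'\times\mathbb B$, with a disc $\D'\supset\overline\D$ and a ball
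$\mathbb B\subset\C^n$. The pull-back of $\Omega$ has a potential $\kappa$ there.
With $r=w+\bar w+\kappa$, the product $\D'\times\mathbb B\times\C$ maps locally
to $P$ as before. In this chart discs are represented by holomorphic maps into
$\mathbb B\times\C\subset\C^N$ whose derivative lies in the Hardy space $H^2$.

Define
$$m_t(\gamma)=\oint(\ell+u\circ f),\qquad
A_t(\gamma)=\int_\D|\gamma'|^2_{g(t)},\qquad
L(\gamma)=\oint|\gamma'|^2_{\hat g}.$$
Fix $\gamma$, a chart and a time $t$. Along the unit circle, $g(t)$ induces on
$\C^N$ a positive definite matrix function of Sobolev class $W^{1,2}$. Such a
function has a spectral factorization in the same class \cite{CG}. This means
that there are holomorphic $V_1,\dots,V_N:\D\to\C^N$, with derivatives in $H^2$,
which form a basis at each point of $\overline\D$ and a $g(t)$-unitary basis at
each point of the circle. For small $z\in\C$ the map $\gamma+z\zeta V_j$ is a
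disc with the same centre. For a functional $\Phi$ put
$$\LL\Phi=\sum_{j=1}^N\p_z\p_{\bar z}\Big|_{z=0}\Phi(\gamma+z\zeta V_j).$$

\begin{lem}\label{var}
Let $t_1<t_*$. For all discs and all $t\in[0,t_1]$,
$$\LL m_t=\p_tm_t,\qquad \LL A_t\le\p_tA_t+N,\qquad \LL L\le C_1(1+L),$$
where $C_1$ depends on $g|_{[0,t_1]}$ but not on the disc or the chart.
\end{lem}

\pf The first identity follows from $m_t=\oint\rho\circ\gamma$ and $\HH\rho=0$.

Pull $g(t)$ back to the $(\zeta,z)$-space by $\gamma+z\zeta V_j$. By the
definitions of $\Psi$ and $T$,
$$\p_z\p_{\bar z}g_{\zeta\bar\zeta}=\Psi_{\zeta\bar\zeta z\bar z}
+\p_\zeta\p_{\bar\zeta}g_{z\bar z}-2\re\p_{\bar\zeta}T_{\zeta z\bar z},$$
and the first term on the right is non-positive. We integrate over smaller discs
and pass to the limit. This is legitimate because the boundary terms contain
only first derivatives of $\gamma$ and $V_j$, and these converge in $L^2$. Let
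$X$ be the Gram matrix of $V_1,\dots,V_N$. Summing over $j$ we get
$$\LL A_t\le\oint\zeta\p_\zeta(|\zeta|^2\tr X)-2\re\oint\zeta\,\tau(\gamma').$$
On the circle $X$ is the identity, so the first integrand equals
$N+\zeta\p_\zeta\log\det X$. Since the frame is holomorphic,
$\p\bp\log\det X$ is the pull-back of $\p\bp\log\det g$. Applying Stokes' theorem
again, we find
$$\LL A_t\le N-\int_\D b(\gamma',\bar\gamma')=N+\p_tA_t .$$

Next, $\p_z\p_{\bar z}|\gamma'|^2_{\hat g}$ is $|\hat\nabla_z\gamma'|^2_{\hat g}$
plus a curvature term. On the circle, $\hat\nabla_z\gamma'$ differs from
$\nabla_\zeta(\zeta V_j)$ by at most $C|\gamma'|$. Hence
$$\LL L\le C\Bigl(1+L+\sum_j\oint|\nabla_\zeta V_j|^2\Bigr)
=C\Bigl(1+L+\oint|\p_\zeta X|^2\Bigr).$$
Let $q$ be the harmonic extension of the boundary values of $\ell$, minus $\ell$.
Then $q_{\zeta\bar\zeta}=-|f'|^2_\Omega$, and $q=0$ on the circle. The curvature
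of $g$ is basic, so along $\gamma$ it is bounded by $C|f'|^2_\Omega$. Thus for
each unit vector $c\in\C^N$ the function $\log|\sum c_jV_j|^2-Cq$ is subharmonic,
and it vanishes on the circle. The same holds for the dual frame. Consequently
$$e^{-Cq}\le X\le e^{Cq}.$$
Almost everywhere on the circle the radial derivative of $X$ is therefore bounded
by $C|dq|$, while its tangential derivative is zero. Finally, Parseval's identity
for the harmonic extension gives $\oint|dq|^2\le C\oint|d\ell|^2\le CL$. \qed

\noindent{\it Proof of Proposition~\ref{exist}:} Fix $t_1<t_*$, put $k=2C_0/\e$
and choose $0<\delta<k/C_1$. For discs $\gamma$ and $t\in[0,t_1]$ consider
$$\Phi(\gamma,t)=m_t(\gamma)-k\bigl(A_t(\gamma)+(N+1)t\bigr)
-\delta\log(1+L(\gamma)).$$
By Lemma~\ref{str}, $|\gamma'|_g^2\ge\e|\p_\zeta(\ell+u\circ f)|^2$. So
Lemma~\ref{area} with $v=u\circ f$ gives
\begin{equation}\label{coer}
m_t\le C_0+(C_0+1)\sup_Mu(t)+\tfrac k2A_t .
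\end{equation}
Thus $\Phi$ is bounded above, and $A_t$ and $L$ are bounded along a maximizing
sequence.

We claim that the maximum is attained. The metrics $g(t)$, $t\le t_1$, are
uniformly equivalent, so $\int_\D|\ell_\zeta|^2$ is bounded along the sequence.
Apply Lemma~\ref{area} with $v=0$ after composing with automorphisms of $\D$.
This shows that the functions $q\ge0$ of the preceding proof are uniformly
bounded. The oscillation of $\ell$ on the circle is controlled by $L$, and
$\ell(0)=0$. Hence the functions $\ell$ are uniformly bounded.

If $C$ is larger than the curvature of $\Omega$, then $|f'|^2_\Omega e^{C\ell}$ is
subharmonic. Comparing it with its Poisson integral and using the bound for $L$,
we get $|f'|^2_\Omega\le C/(1-|\zeta|)$. So the maps $f$ are uniformly
$\frac12$-H\"older, and a subsequence converges uniformly on $\overline\D$. Take
a chart around the limit and normalize the lifts by $\operatorname{Im}w(0)=0$.
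Their derivatives are bounded in $H^2$. A further subsequence converges
uniformly, with derivatives converging weakly in $H^2$ and with convergent
times. Under this convergence $m$ is continuous, while $A$ and $L$ are lower
semicontinuous. This proves the claim.

If the maximum were attained at a time $t>0$, then $\p_t\Phi\ge0$ and
$\LL\Phi\le0$ there. But Lemma~\ref{var} gives
$\p_t\Phi-\LL\Phi\le-k+\delta C_1<0$. So it is attained at $t=0$, and
$\Phi\le C_0$ by (\ref{coer}). On constant discs this reads
$$u\le C_0+2C_0(N+1)\,t/\e .$$
Since $t_1$ was arbitrary, the bound holds on $[0,t_*)$, and Lemma~\ref{ext}
shows that $t_*=\infty$. \qed

\section{Proof of Theorem~\ref{th1} and Theorem~\ref{th2}}

Both theorems will follow from

\begin{prop}\label{pos}
Let $M$ be uniruled. There is $t_1>0$ such that, for all sufficiently small
$\e$, the lowest eigenvalue $\Lambda$ of the operator $2d^*d+R$ on functions on
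$(M,\omega(t_1))$ is positive.
\end{prop}

We need three lemmas. For a real function $\phi$ on $M$ put
$$R_\phi=s_C+2\Delta\phi-|\tau-\p\phi|^2 ,$$
so that $R_0=R$.

\begin{lem}\label{mono}
Let $\HH\phi=h$, and let $p$ and $\Theta$ be associated with $\xi=\tau-\p\phi$
as in Lemma~\ref{boch}. Then
$$\HH R_\phi\ge|b-p+\Theta|^2,\qquad
\tr(b-p+\Theta)=R_\phi+|\xi|^2+\tr p-\langle\xi,\tau\rangle .$$
\end{lem}

\pf The local function $\psi=\log\det g-2\phi$ satisfies
$\HH\psi=-\tr b+s_C-2h=0$. Moreover
$$-\psi_{i\bar j}=b_{i\bar j}-p_{i\bar j}-\overline{p_{j\bar i}},\qquad
R_\phi=-\Delta\psi-|\xi|^2,\qquad \tr p=-h-\Delta\phi=-\dot\phi .$$
Since $\tr\Theta=-\langle\xi,\tau\rangle$, these give the trace formula. They
also give
$$\HH(-\Delta\psi)=-\dot g^{i\bar j}\psi_{i\bar j}=|b|^2-2\re\langle b,p\rangle .$$
We have $\beta_{ij}=\p_i\xi_j-\p_j\xi_i$. Hence, by (\ref{Tdot}),
\begin{align*}
\dot\xi_i&=T_{ik\bar j}b_{j\bar k}
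-g^{k\bar l}(\p_ip_{k\bar l}-\p_kp_{i\bar l})+\p_i\tr p\\
&=\nabla_kp_{i\bar k}+T_{ik\bar j}(b-p)_{j\bar k}.
\end{align*}
Lemma~\ref{boch}(ii) for the trivial line bundle gives
$$\HH|\xi|^2\le-|p|^2-|\Theta|^2-2\re\langle b-p,\Theta\rangle .$$
Subtracting this from the formula for $\HH(-\Delta\psi)$ finishes the proof. \qed

Let $\mu=e^{-f}\omega^n$, where $f$ is a smooth function on $M$. For an invariant
$(1,0)$-form $\alpha$, the identity preceding (\ref{h}) and Stokes' theorem on
$M$ give
\begin{equation}\label{ibp}
\int g^{i\bar j}\p_{\bar j}\alpha_i\;\mu=-\int\langle\alpha,\tau-\p f\rangle\,\mu .
\end{equation}
Define
$$\GG=\int(R+|\p f|^2)\,\mu,\qquad
H=\int h\,\mu=\int\langle\tau,\tau-\p f\rangle\,\mu\ge0 .$$
Taking $\alpha=\p(f-\phi)$ in (\ref{ibp}) we get
$\int(R_f-R_\phi)\mu=\int|\p(f-\phi)|^2\mu$. Therefore
\begin{equation}\label{G}
\GG=\int\bigl(R_\phi+|\p(f-\phi)|^2\bigr)\mu\qquad\mbox{for every }\phi .
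\end{equation}
Using this with $\phi=f$, and (\ref{ibp}) with $\alpha=\p f$, we also get
\begin{equation}\label{GH}
\GG+H=\int(s_C+\Delta f)\,\mu .
\end{equation}
Given a smooth positive probability measure at time $t_1$, we can solve the
conjugate heat equation backwards. This produces smooth positive probability
measures $\mu_t=e^{-f}\omega^n$, $0\le t\le t_1$, such that for every smooth $v$
\begin{equation}\label{conj}
\frac d{dt}\int v\,\mu_t=\int\HH v\,\mu_t .
\end{equation}

\begin{lem}\label{Gdot}
Along such a family, $\dot\GG\ge(\GG-H)^2/N$.
\end{lem}

\pf Fix $t_0<t_1$ and solve $\HH\phi=h$ for $t\ge t_0$ with $\phi(t_0)=f(t_0)$.
The second term in (\ref{G}) vanishes to second order at $t_0$. By (\ref{conj})
and Lemma~\ref{mono},
$$\dot\GG(t_0)\ge\int|b-p+\Theta|^2\mu
\ge\frac1N\Bigl|\int\tr(b-p+\Theta)\,\mu\Bigr|^2 .$$
At $t_0$ we have $\xi=\tau-\p f$, so $\int(|\xi|^2+\tr p)\mu=0$ by (\ref{ibp}).
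The last integral above is therefore $\GG-H$. \qed

Uniruledness enters only through the following standard fact.

\begin{lem}\label{eta}
If $M$ is uniruled, it carries a smooth closed non-negative $(n-1,n-1)$-form
$\eta$ with $\int_M\Ric\wedge\eta>0$.
\end{lem}

\pf Non-constant maps $\C P^1\to M$ form countably many families, and their
images cover $M$. By Sard's theorem, for one such map the pull-back of $TM$ is
generated by global sections at some point. This bundle is then a sum of line
bundles of non-negative degree. It receives a non-zero map from $T\C P^1$, so its
degree is at least $2$. The deformations of the map are unobstructed, and for a
small ball $B$ of them the evaluation $B\times\C P^1\to M$ is a submersion. Let
$\eta$ be the direct image of the pull-back of a non-negative, non-zero,
compactly supported form of top degree on $B$. \qed

\noindent{\it Proof of Proposition~\ref{pos}:} Take $\eta$ from Lemma~\ref{eta}
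and fix $t_1$ with $\int(\Omega-t_1\Ric)\wedge\eta\le-1$. In this proof $c$ and
$C$ denote positive constants independent of $\e$. The left side of
(\ref{class}) is non-negative, $u\ge0$, and $\Omega\wedge\eta\le C\Omega^n$.
Hence
\begin{equation}\label{big}
\e\int u(t_1)\,\Omega^n\ge c .
\end{equation}
Suppose that $\Lambda\le0$ for a sequence $\e\to0$. If $\mu=v^2\omega^n$, then
$\GG=\int(2|dv|^2+Rv^2)\,\omega^n$. So the positive first eigenfunction defines a
probability measure $\mu_{t_1}$ with $\GG(t_1)\le0$. We extend it backwards as
above and put
$$U=\int u\,\mu_{t_1}=\int_0^{t_1}\!\!\int\sigma\,\mu_t\,dt .$$
We shall show that $\e U\to0$, and then that this contradicts (\ref{big}).

\medskip\noindent{\it Step 1. Integral bounds.}
At $t=0$ we have $R=\tr_\Omega\Ric-\e n^2\ge-C$. By Lemma~\ref{Gdot},
$-C\le\GG\le0$ on $[0,t_1]$ and $\int_0^{t_1}(\GG-H)^2dt\le C$. Since
$|\tau|^2\le N|T|^2\le2Nh$, it follows that
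\begin{equation}\label{e1}
\int_0^{t_1}H\,dt\le C,\qquad \int_0^{t_1}\!\!\int|\tau|^2\mu_t\,dt\le C .
\end{equation}
Let $\phi$ solve $\HH\phi=h$ with $\phi(0)=0$. The maximum principle gives
$\phi\ge0$ and, by Lemma~\ref{mono}, $R_\phi\ge-C$. Note also that
$\HH e^{-\phi}=-e^{-\phi}(h+|\p\phi|^2)$. From (\ref{G}), (\ref{conj}) and
(\ref{e1}) we obtain
\begin{equation}\label{e2}
\int|\p(f-\phi)|^2\mu_t\le C,\qquad \int\phi\,\mu_{t_1}\le C,\qquad
\int_0^{t_1}\!\!\int e^{-\phi}|\p\phi|^2\mu_t\,dt\le1 .
\end{equation}

\noindent{\it Step 2. $\e U\to0$.}
Let $y=\log(1+\sqrt\e\,u)$. By (\ref{u}),
$$y\ge0,\qquad y(0)=0,\qquad \HH y\ge|\p y|^2,\qquad |\dot y|\le|\tau| .$$
Apply (\ref{ibp}) to the measure $e^{-\phi}\mu_t$:
\begin{align*}
\int e^{-\phi}\HH y\,\mu_t
&=\int e^{-\phi}\bigl(\dot y+\re\langle\p y,\tau-\p f-\p\phi\rangle\bigr)\mu_t\\
&\le\int e^{-\phi}\Bigl(|\tau|+\tfrac12\HH y
+\tfrac12|\tau-\p(f-\phi)-2\p\phi|^2\Bigr)\mu_t .
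\end{align*}
By (\ref{e1}) and (\ref{e2}), $\int_0^{t_1}\!\int e^{-\phi}\HH y\,\mu_t\,dt\le C$.
Furthermore,
$$\HH(e^{-\phi}y)
=e^{-\phi}\bigl(\HH y-y(h+|\p\phi|^2)+2\re\langle\p\phi,\p y\rangle\bigr)
\le e^{-\phi}\bigl(2\HH y+|\p\phi|^2\bigr).$$
Hence $\int e^{-\phi}y\,\mu_{t_1}\le C$ by (\ref{conj}). On the set
$Y=\{u(t_1)>\e^{-3/4}\}$ we have $y\ge\frac14|\log\e|$. For $a>0$ split $Y$
according to whether $\phi>a$ or $\phi\le a$. Using (\ref{e2}) on the first part,
we get
$$\mu_{t_1}(Y)\le\frac Ca+\frac{Ce^a}{|\log\e|}.$$
As $a$ is arbitrary, $\mu_{t_1}(Y)\to0$. By Proposition~\ref{exist},
$$\e U\le\e^{1/4}+C\mu_{t_1}(Y)\longrightarrow0 .$$

\noindent{\it Step 3. An entropy bound.}
Let $v=\log(\mu_t/\Omega^n)=\log(\omega^n/\Omega^n)-f$ and
$\mathcal E(t)=\int v\,\mu_t$. Since $\GG(0)\le0$, we have
$\int|\p f|^2\mu_0\le C$. So the Sobolev inequality on $(M,\Omega)$ gives
$\mathcal E(0)\le C$. We have $\int\dot v\,\mu_t=0$, and thus (\ref{conj}) and
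(\ref{GH}) give
$$\dot{\mathcal E}=-\int\Delta v\,\mu_t=\GG+H-\int\tr_\omega\Ric\;\mu_t
\le H+C\int\sigma\,\mu_t .$$
Therefore $\mathcal E(t_1)\le C(1+U)$.

\medskip\noindent{\it Step 4. Comparison of the two means of $u$.}
We now work at time $t_1$ and write $\mu=\mu_{t_1}$. By Yau's theorem
\cite{Yau2} there is a K\"ahler form $\Omega_\chi=\Omega+i\p\bp\chi$ with
$\Omega_\chi^n=\mu$ and $\sup\chi=0$. By Tian's estimate \cite{T}, all K\"ahler
potentials so normalized satisfy $\int e^{-c\chi}\Omega^n\le C$, with constants
depending only on $(M,\Omega)$. Jensen's inequality then gives
$$c\int(-\chi)\,\mu\le\mathcal E(t_1)+\log\int e^{-c\chi}\Omega^n\le C(1+U).$$
The form $\eta_\chi=\sum_{j=0}^{n-1}\Omega_\chi^j\wedge\Omega^{n-1-j}$ is closed
and positive. It satisfies $\int\Omega\wedge\eta_\chi=n$ and
$\Omega^n-\mu=-i\p\bp\chi\wedge\eta_\chi$. Hence
$$\int i\p\chi\wedge\bp\chi\wedge\eta_\chi=\int\chi\,(\Omega^n-\mu)\le C(1+U).$$
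On the other hand, (\ref{class}) for $\eta_\chi$ and the bound $\e u\le C$ give
$$\e\int i\p u\wedge\bp u\wedge\eta_\chi\le C .$$
By the Cauchy--Schwarz inequality and Step 2,
$$\e\int u\,\Omega^n=\e U+\e\int i\p u\wedge\bp\chi\wedge\eta_\chi
\le\e U+C\sqrt{\e(1+U)}\longrightarrow0 .$$
This contradicts (\ref{big}). \qed

\noindent{\it Proof of Theorem~\ref{th1}:} Clearly (ii) implies (iii). If (iii)
holds, then $K$ is not pseudo-effective by \cite{Y2}, Theorem~1.1, and so $M$ is
uniruled by \cite{O}, Theorem~1.1.

Assume (i). If $n=1$, then $M=\C P^1$ and (ii) holds. For $n\ge2$ take the metric
$\omega=\omega(t_1)$ of Proposition~\ref{pos}. By (\ref{sM}) its conformal
Laplacian satisfies
$$\frac{4(2n-1)}{2n-2}\,d^*d+s^M\ge2(2d^*d+R)\ge2\Lambda>0 .$$
Let $v>0$ be a first eigenfunction of the conformal Laplacian. Then
$v^{2/(n-1)}\omega$ is a Hermitian metric of positive scalar curvature. \qed

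\noindent{\it Proof of Theorem~\ref{th2}:} We use the same metric $\omega$,
without the conformal change. Denote by ${\bf c}$ the Clifford action of forms on
the spinor bundle $\Lambda^{0,\bullet}M\otimes K^{\frac12}$. Bismut's
Weitzenb\"ock formula (\cite{B}, Theorem~2.3; \cite{MM}, Theorem~1.4.7) is
$$\Box^2=(\nabla^B)^*\nabla^B+\frac{s^M}4-\frac{|T^M|^2}8
-\frac12\,{\bf c}(i\p\bp\omega),$$
where $\nabla^B$ is the unitary connection induced by the Bismut connection. For
$n=2$ this is the formula used in \cite{AGI}.

If a real $(1,1)$-form $\alpha$ has eigenvalues $\alpha_j$, then
${\bf c}(\alpha\wedge\alpha)={\bf c}(\alpha)^2+|\alpha|^2$ has eigenvalues
$|\alpha|^2-(\sum\pm\alpha_j)^2$. Hence ${\bf c}(F^2)\le|F|^2$. Since $\Omega$ is
positive, we also have ${\bf c}(\Omega^2)\ge|\Omega|^2-\sigma^2$. So (\ref{anom})
gives
$${\bf c}(i\p\bp\omega)\le h-\tfrac12|T^M|^2 .$$
Substituting this and (\ref{sM}) in Bismut's formula, we obtain
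$$\Box^2\ge(\nabla^B)^*\nabla^B+\frac R2 .$$
By Kato's inequality every eigenvalue $\lambda$ of $\Box$ satisfies
$\lambda^2\ge\Lambda/2>0$. The theorem follows by Hodge theory. \qed

\section{Examples}

We begin with a case where the flow is explicit. Suppose that $\Ric=c\,\Omega$
with $c>0$. Then $u$ depends only on $t$, and $\omega=a(t)\Omega$ with
$$\dot u=\frac na,\qquad \dot a=\frac{2n\e}a-c,\qquad
R=\frac{nc}a-\frac{\e n^2}{a^2}.$$
The K\"ahler--Ricci flow becomes extinct at $t=1/c$. Here instead $a$ tends to
$2n\e/c$, the function $u$ grows like $ct/2\e$, and $R$ tends to $c^2/4\e$. In
particular, the order of the bound in Proposition~\ref{exist} is sharp.

The metrics in Theorem~\ref{th1} cannot in general be K\"ahler. For each $n\ge3$,
Sha and Wang \cite{SW} constructed a uniruled projective $n$-fold with
$K\cdot\alpha^{n-1}>0$ for every K\"ahler class $\alpha$. They showed by surgery
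theory that it has a Riemannian metric of positive scalar curvature. By
Theorem~\ref{th1} it has one which is compatible with its complex structure. No
such metric is even conformally K\"ahler, because all metrics in a conformal
class of positive Yamabe constant have positive total scalar curvature.

Finally, $M$ has to be assumed K\"ahler in both theorems. For $n\ge2$ the Hopf
manifold $S^{2n-1}\times S^1$ contains no rational curve, while its product
metric is Hermitian and has positive scalar curvature. Next let
$Z=T^4\times S^2$ be the twistor space of a flat torus. The product of the flat
and round metrics is Hermitian and has positive scalar curvature. The projection
$\pi:Z\to\C P^1$ is holomorphic, its holomorphic sections cover $Z$, and
$K=\pi^*{\mathcal O}(-4)$. For $K^{\frac12}=\pi^*{\mathcal O}(-2)$, restriction to
a section shows that $H^1(\C P^1,{\mathcal O}(-2))=\C$ injects into
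$H^1(Z,{\mathcal O}(K^{\frac12}))$. Thus the vanishing theorem of \cite{AGI},
which holds for all compact complex spin surfaces, fails for non-K\"ahler
threefolds.

\end{document}
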